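\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\vep}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[Liouville first passage percolation in high dimensions]
{The distance exponent of Liouville first passage percolation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liouville first passage percolation is the random metric on $\R^d$ obtained by
weighting Euclidean length with $e^{\xi h}$, where $h$ is a mollified
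log-correlated Gaussian field. Let $\lambda_d(\xi)$ and $1-\xi Q_d(\xi)$ be its
set-to-set and point-to-point distance exponents. We show that, for
$\xi=a/\sqrt d$ and $d\to\infty$,
\[
 \lambda_d(\xi)\to\Lambda(a),\qquad 1-\xi Q_d(\xi)\to\min\{\Lambda(a),1\},
\]
where $\Lambda$ is given by a variational formula of Parisi type. This
determines the leading asymptotics of the critical parameter, and of the
dimension exponent $\mathsf d_\gamma$ when $\gamma$ is proportional to
$\sqrt d$. It also shows that, for large $d$, the phase $Q_d=0$ predicted by
Ding, Gwynne and Zhuang contains every $\xi\ge2/\sqrt d$, which is the correct
order. The proof combines a comparison with a spherical spin glass at a fixed
mollification scale with multiscale estimates that are uniform in the dimension.
\end{abstract}

\maketitle

\noindent{\small{\it MSC 2020.} 60K35, 60G15, 60D05, 82B44.

\noindent{\it Keywords and phrases.} First passage percolation, log-correlated
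field, Liouville quantum gravity, distance exponent, spherical spin glass.}

\section{Introduction and main result}

\subsection{Liouville first passage percolation}
In Liouville first passage percolation, the cost of a path is the integral along
it of the exponential of a mollified log-correlated field. For $d=2$ the rescaled
metric converges to the Liouville quantum gravity metric \cite{DDDF,GM}. Finding
the exponent of the rescaling is a central open problem, equivalent in the
subcritical phase to finding the Hausdorff dimension of that metric. In this
paper we determine the exponent in the limit $d\to\infty$.

For $d\ge2$ and $0\le s\le t$, let $h_{s,t}$ be the smooth centred Gaussian field
on $\R^d$ with covariance
\begin{equation}\label{e:cov}
 \E[h_{s,t}(x)h_{s,t}(y)]=\int_s^t\exp\big(-\tfrac12e^{2r}|x-y|^2\big)\,dr .
\end{equation}
These fields are additive in the interval $[s,t]$ and independent for disjoint
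intervals. The field $h_t:=h_{0,t}$ is a log-correlated field mollified at scale
$e^{-t}$. Given $\xi>0$, the length of a piecewise $C^1$ path $P$ is
\[
 L_t(P):=\int_Pe^{\xi h_t(x)}\,|dx| .
\]
We write $B(z,\rho)$ for a closed Euclidean ball, and $B(\rho):=B(0,\rho)$.

\subsection{Distance exponents}
Let $S_t$ be the infimum of $L_t(P)$ over paths $P\subset B(2)$ of Euclidean
diameter at least $1$. The \emph{set-to-set exponent} is
\begin{equation}\label{e:lambda}
 \lambda_d(\xi):=-\lim_{t\to\infty}t^{-1}\E[\log S_t].
\end{equation}
The limit exists by Proposition~\ref{p:sub} below. Let $D_t$ be the infimum of
$L_t(P)$ over paths from $0$ to $e_1$ in $(-2,2)^d$. Ding, Gwynne and Zhuang
\cite[Proposition 1.1]{DGZ1} proved that there is a continuous non-increasing
function $Q_d$ such that\footnote{A compactly supported kernel is used in
\cite{DGZ1}. This does not affect the exponents (compare \cite[Remark 1.1]{CZ1}).
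Indeed, under the spectral measure of $h_t$ the logarithm of the frequency has
density $p_t(u)=\P(u-t\le\log|Z|\le u)$, where $Z$ has the spectral law of the
kernel. If two such fields are built from one Fourier white noise, then their
difference has variance
$\int(\sqrt{p_t}-\sqrt{p_t'})^2\le2\E\big|\log|Z|-\log|Z'|\big|$. For fixed $d$ it
is therefore $O(\sqrt t)$ on bounded sets, by \eqref{e:dudley}.}
\begin{equation}\label{e:Q}
 \operatorname{median}(D_t)=e^{-(1-\xi Q_d(\xi))t+o(t)}.
\end{equation}
They also proved that the rescaled metrics are tight when
$\xi<\xi_{\rm crit}(d):=\sup\{\xi:Q_d(\xi)>\sqrt{2d}\}$. For
$\gamma\in(0,\sqrt{2d})$, the \emph{dimension exponent} $\mathsf d_\gamma$ is
defined by
\[
 Q_d(\gamma/\mathsf d_\gamma)=\frac d\gamma+\frac\gamma2 .
\]
It plays the role of the Hausdorff dimension of the limiting metric; see
\cite{CZ1,CZ2}.

\subsection{Known bounds}
The relation between $\xi$ and $Q_d$ in higher dimensions is raised as an open
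problem in \cite[Section 7]{DGZ1}. That paper gives
\begin{equation}\label{e:old}
 \frac1\xi-\sqrt{2d}\le Q_d(\xi)\le\frac1\xi+\sqrt2,\qquad
 \frac1{2\sqrt{2d}}\le\xi_{\rm crit}(d)\le\frac1{\sqrt{2d}-\sqrt2}.
\end{equation}
Contreras Hip and Zhuang \cite{CZ1} sharpened such bounds for the set-to-set
exponent. For $\gamma=g\sqrt d$ and large $d$ their estimates place
$\mathsf d_\gamma/d$ between $1+g^2/2$ and $1+g^2/2+\sqrt2g$.

In \cite[Theorem 1.7]{DGZ2} it was shown that, for fixed $\xi$ and large $d$,
set-to-set distances are polynomially smaller than the mollification scale. This
led the authors to predict a phase, absent in the plane, in which $Q_d=0$ and the
two exponents differ. By \eqref{e:old}, the whole subcritical phase lies in the
range where $\xi$ is at most of order $d^{-1/2}$. For $\xi=a/\sqrt d$ and
$d\to\infty$, the bounds just quoted confine the exponents only to the interval
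$[0,\sqrt2a]$.

\subsection{The high-dimensional limit}
Our formula uses the Crisanti--Sommers functional of a spherical spin glass. For
$t\in\mathbb N$ put
\[
 \zeta_t(r):=\sum_{j=1}^{\lceil e^{2t}\rceil}\frac{r^{2j}}{2j}.
\]
For a positive definite $n\times n$ matrix $A$ with unit diagonal, a probability
vector $w\in\R^n$ and $\beta>0$, define
\begin{equation}\label{e:CS}
\begin{split}
 \mathcal C_{t,\beta}(A,w):=\frac12\inf_{\alpha,\Psi}\Big\{
 &\beta^2\int_0^n\alpha(s)\sum_{i,j}w_iw_j\zeta_t'(\Psi_{ij}(s))\Psi'_{ij}(s)\,ds\\
 &+\int_0^{s_*}\tr\big[\hat\Psi(s)^{-1}\Psi'(s)\big]ds
 +\log\det\big(A-\Psi(s_*)\big)\Big\}.
\end{split}
\end{equation}
Here $\alpha\colon[0,n]\to[0,1]$ is right-continuous and non-decreasing with
$\alpha(0)=0$ and $s_*:=\inf\{s:\alpha(s)=1\}<n$. The Lipschitz matrix path $\Psi$
increases from $0$ to $A$ in the positive semidefinite order, with
$\tr\Psi(s)=s$ and $\det(A-\Psi(s_*))>0$. Finally,
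$\hat\Psi(s):=\int_s^n\alpha\Psi'$. We set
$\mathcal P_t(A,w):=\lim_{\beta\to\infty}\beta^{-1}\mathcal C_{t,\beta}(A,w)$.

Let $\mathcal A_{t,n}$ consist of those $A$ for which $A_{i,i+1}>1-e^{-2t}$ for
all $i<n$ and $A_{1n}<0.99$. These are Gram matrices of chains on a sphere that
cover a macroscopic distance in steps of order $e^{-t}$. Define
\begin{equation}\label{e:Phi}
 \Phi_t(a):=t+\sup_{n\ge2}\ \sup_{A\in\mathcal A_{t,n}}\ \min_w
 \Big\{a\,\mathcal P_t(A,w)+\sum_{i=1}^nw_i\log w_i\Big\}.
\end{equation}

\begin{thm}[Distance exponents in high dimensions]\label{t:main}
For every $a>0$ the limit
\[
 \Lambda(a):=\lim_{t\to\infty}\Phi_t(a)/t
\]
exists. If $\sqrt d\,\xi_d\to a$ as $d\to\infty$, then
\begin{equation}\label{e:main}
 \lambda_d(\xi_d)\to\Lambda(a),\qquad
 1-\xi_dQ_d(\xi_d)\to\min\{\Lambda(a),1\}.
\end{equation}
If moreover $\Lambda(a)>1$, then $Q_d(\xi_d)=0$ for all sufficiently large $d$.
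\end{thm}

Spin glass descriptions of high-dimensional Gaussian environments go back to
M\'ezard and Parisi \cite{MP} for directed manifolds. Fyodorov and Bouchaud
\cite{FB} studied a single particle in a log-correlated potential from this point
of view, and Ben Arous and Kivimae \cite{BK} give a rigorous treatment of
directed polymers. Our paths are undirected, and their cost is not linear in the
field. Moreover, the exponents in \eqref{e:main} are defined by sending
$t\to\infty$ \emph{before} $d\to\infty$. Most of our work goes into exchanging
these limits.

\subsection{Critical parameter and dimension}
The following properties of $\Lambda$ allow us to invert \eqref{e:main}.

\begin{thm}[Bounds on the limit]\label{t:bounds}
The function $\Lambda$ is non-decreasing and $\sqrt2$-Lipschitz, and
\begin{equation}\label{e:bounds}
 0<\sup_{\eta>0}\big(a\eta e^{-\eta^2/4}-\tfrac12\eta^2\big)\le\Lambda(a)\le\sqrt2\,a .
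\end{equation}
\end{thm}

\begin{cor}[Phase diagram]\label{c:phase}
As $d\to\infty$ the following hold.
\begin{enumerate}
\item[(a)] $\sqrt d\,\xi_{\rm crit}(d)\to a_c$, where $a_c\in(0.35,0.6)$ is the
unique solution of $1-\Lambda(a)=\sqrt2a$.
\item[(b)] If $\gamma=g\sqrt d$ with $g\in(0,\sqrt2)$, and $a(g)$ is the unique
solution of $1-\Lambda(a)=a(1/g+g/2)$, then
\[
 \frac{\mathsf d_\gamma}d\to\frac{1+g^2/2}{1-\Lambda(a(g))}>1+\frac{g^2}2 .
\]
\item[(c)] For all large $d$ we have $\lambda_d(2/\sqrt d)>1$, and $Q_d(\xi)=0$
for every $\xi\ge2/\sqrt d$.
\end{enumerate}
\end{cor}

Since $Q_d(\xi)>0$ for $\xi<1/\sqrt{2d}$ by \eqref{e:old}, the order in (c) is
optimal. We do not have a closed form for $\Lambda$. We also do not prove that
$\Lambda$ takes the value $1$ only once, which would identify the exact constant
in (c).

\subsection{Outline}
Section~\ref{s:gauss} collects Gaussian estimates. The main one says that a rare
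event can be made typical by changing the field substantially in only a few unit
balls. In Section~\ref{s:sub} we use it to prove approximate subadditivity with
an error that does not depend on $d$. In Section~\ref{s:up} we let $d\to\infty$
at fixed $t$, which yields \eqref{e:Phi} and the upper bounds in
Theorem~\ref{t:main}. The lower bounds are proved in Section~\ref{s:low} by gluing
near-optimal paths. Theorem~\ref{t:bounds} and Corollary~\ref{c:phase} are proved
in Section~\ref{s:bounds}.

\section{Gaussian estimates}\label{s:gauss}

We fix notation and record standard bounds in Section~\ref{ss:sup}. The
localization lemma is proved in Section~\ref{ss:loc}.

\subsection{Suprema and concentration}\label{ss:sup}
Put $a:=\xi\sqrt d$ and $F_t:=-h_t/\sqrt d$, so that $L_t(P)=\int_Pe^{-aF_t}$.
We keep $a$ in a fixed bounded interval. Constants $C$ may depend on this
interval and change from line to line, but they never depend on $d$. The scales
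$s,t,u$ are integers unless stated otherwise. The fields
\[
 F^{(s)}_u(x):=(F_{s+u}-F_s)(e^{-s}x),\qquad u\ge0,
\]
have the same joint law as $(F_u)_{u\ge0}$ and are independent of $F_s$. We write
$L^{(s)}_u$ for length with respect to $F^{(s)}_u$.

Let $Z$ be a centred Gaussian field on a subset of a ball of radius $\rho$ in
dimension at most $2d$. Suppose that $\E Z(x)^2\le\sigma^2$ and
$\|Z(x)-Z(y)\|_2\le\kappa|x-y|$. By Dudley's bound and Gaussian concentration
\cite{LT}, for every $b\ge1$,
\begin{equation}\label{e:dudley}
 \P\Big(\sup|Z|>C\sigma\sqrt{d\,\big(b+\log(2+\kappa\rho/\sigma)\big)}\Big)\le e^{-bd}.
\end{equation}

\begin{lem}[Oscillations]\label{l:osc}
Fix $K\ge1$, and let $C$ depend on $K$. Let $T\ge2$, $2\le R\le e^{KT}$ and
$\theta\in[1/K,K]$. Each of the following bounds holds on $B(e^{KT})$,
simultaneously for all $s\le T$, with probability at least $1-e^{-KTd}$:
\begin{enumerate}
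\item[(i)] $|F_s|\le CT$;
\item[(ii)] $|F_s(x)-F_s(y)|\le C\sqrt{T\log R}$ whenever $|x-y|\le Re^{-s}$;
\item[(iii)] $|F_s(\theta x)-F'_s(x)|\le C\sqrt T$, for a suitably coupled copy
$F'$ of $F$.
\end{enumerate}
The same bounds hold for the expected suprema.
\end{lem}

\begin{proof}
Apply \eqref{e:dudley} with $\kappa\le Ce^{CT}$. For (i) the variance of $h_s$ is
$s$. For (ii) the variance of $h_s(x)-h_s(y)$ is at most $C\log R$. For (iii) we
may assume that $r:=\log\theta\ge0$. Then $(h_s(\theta\,\cdot))_s$ has the law of
$(h_{r,r+s})_s$, and $h_{r,r+s}-h_s=h_{s,s+r}-h_r$ has bounded variance.
\end{proof}

For $\rho\ge2r>0$ define
\[
 X_t(\rho,r):=-\log\inf\{L_t(P):P\subset B(\rho),\ \diam P\ge r\},\qquad
 \chi_t:=\E X_t(2,1).
\]
Thus $\chi_t=-\E\log S_t$ and $\chi_0=0$. By Lemma~\ref{l:osc}(i),
$|\chi_t|\le Ct$, and $\chi_t$ is $Ct$-Lipschitz in $a$.

\begin{lem}[Concentration]\label{l:conc}
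For $t\ge1$ and $v\ge0$,
\[
 \P\big(|X_t(\rho,r)-\E X_t(\rho,r)|\ge v\big)\le2e^{-dv^2/(2a^2t)}.
\]
Moreover, $\E X_t(\rho,1)\le\chi_t+C\sqrt{t\log\rho}$ for $\rho\ge2$, and
$|\E X_t(\rho,r)-\chi_t|\le C_{\rho,r}\sqrt t$.
\end{lem}

\begin{proof}
The variable $X_t(\rho,r)$ is $a$-Lipschitz in $F_t$ for the supremum norm, and
$F_t$ has variance $t/d$. This gives the tail bound. A path of diameter at least
$r$ contains a subpath of diameter at least $r$ that lies in a ball of radius
$r$. Using an $r$-net of $B(\rho)$, we see that $X_t(\rho,r)$ lies between
$X_t(2r,r)$ and the maximum of $(3\rho/r)^d$ translates of $X_t(2r,r)$. The other
two claims follow from the tail bound and Lemma~\ref{l:osc}(iii).
\end{proof}

\subsection{Localizing the cost of a rare event}\label{ss:loc}

\begin{lem}[Localization]\label{l:loc}
Let $t,b\ge1$, and let $\mathcal E$ be an event for $(F_s)_{s\le t}$ with
$\P(\mathcal E)\ge e^{-bd}$. With probability at least $1-e^{-bd}$ there are
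$\tilde F\in\mathcal E$ and a union $U$ of fewer than $t$ open unit balls such
that, for all $s\le t$,
\[
 |F_s-\tilde F_s|\le3\sqrt{bt}\ \text{ on }\R^d,\qquad
 |F_s-\tilde F_s|\le4\sqrt b\ \text{ on }\R^d\setminus U .
\]
\end{lem}

\begin{proof}
By Borell's isoperimetric inequality \cite{Bor}, with probability at least
$1-e^{-bd}$ we have $F=\tilde F+\phi$, where $\tilde F\in\mathcal E$ and $\phi$
has Cameron--Martin norm at most $2\sqrt{2bd}$. For such a $\phi$,
\[
 \Big(\sum_ic_i\phi_{s_i}(x_i)\Big)^2
 \le8b\operatorname{Var}\Big(\sum_ic_ih_{s_i}(x_i)\Big).
\]
Taking a single point gives the first bound. Now suppose that $x_1,\dots,x_N$ are
at mutual distance at least $1$, and that $|\phi_{s_i}(x_i)|>4\sqrt b$ for each
$i$. By \eqref{e:cov}, the covariances at distinct points lie in $[0,1]$.
Choosing suitable signs $c_i$, we get $16bN^2<8b(Nt+N^2)$, so $N<t$. The open
unit balls around a maximal such family form the set $U$.
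\end{proof}

\section{Approximate subadditivity}\label{s:sub}

Subadditivity arguments for fixed $d$ appear in \cite{DGZ1}. We need an
inequality for set-to-set distances with an error that is uniform in $d$. A
direct union bound over the locations of unit crossings loses a term of order
$T$. Lemma~\ref{l:loc} avoids this loss for paths whose diameter is a multiple
of $T$.

\begin{lem}[Uniform bound for long paths]\label{l:long}
Let $T\ge2$. With probability at least $1-e^{-Td}$, for all $0\le s,u\le T$ and
every path $P\subset B(e^{3T})$ with $\diam P\ge10T$,
\[
 L^{(s)}_u(P)\ge\exp\big(-\chi_u-C\sqrt{T\log T}\big).
\]
\end{lem}

\begin{proof}
The case $u=0$ is trivial. Fix $u\ge1$ and $s$, and put $R:=10T$. For $z$ in a
$1$-net of $B(e^{3T})$, let $\mathcal E_z$ be the event that all paths in
$B(z,R+1)$ of diameter at least $1$ satisfy the claimed bound. By
Lemma~\ref{l:conc} we have $\P(\mathcal E_z)\ge\frac12$ for a suitable $C$. Apply
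Lemma~\ref{l:loc} to $F^{(s)}$ and $\mathcal E_z$ with $b=CT$. The failure
probability is small enough for a union bound over $z$, $s$ and $u$.

The path $P$ has a subpath that runs from some point $y$ to $\partial B(y,R)$
inside $B(y,R)$. Choose $z$ within distance $1$ of $y$. The distances from $y$ to
points of the exceptional set $U$ fill fewer than $T$ intervals of length $2$.
Hence some shell of width $1$ around $y$, inside $B(y,R)$, avoids $U$. A subpath
crossing this shell satisfies the bound for $\tilde F$, and therefore for
$F^{(s)}$ up to a factor $e^{-4a\sqrt b}$.
\end{proof}

\begin{lem}[Coarse graining]\label{l:cg}
Let $s,u\le T$ and $r:=20Te^{-s}\le1$. On the event in Lemma~\ref{l:osc}(ii) with
$R=40T$, every path $P\subset B(6)$ with $\diam P\ge1$ has a subpath $P'$ with
$r\le\diam P'\le2r$ and
\[
 L^{(s)}_u(e^sP')\le\exp\big(X_s(6,1)+C\sqrt{T\log T}\big)\,L_{s+u}(P).
\]
\end{lem}

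\begin{proof}
We may assume that the endpoints of $P$ are at distance at least $1$. Let $y_0$
be its starting point, and let $y_{j+1}$ be its first point after $y_j$ at
distance $r$ from $y_j$. This defines $y_0,\dots,y_n$ with $n\ge1$. Let $P_j$ be
the subpath from $y_j$ to $y_{j+1}$, and put $W:=\sum_{j<n}e^{-aF_s(y_j)}$. The
polygon through $y_0,\dots,y_n$ and the endpoint of $P$ lies in $B(6)$ and has
diameter at least $1$. Therefore
\[
 e^{-X_s(6,1)}\le2r\,e^{C\sqrt{T\log T}}\,W .
\]
On the other hand,
\[
 L_{s+u}(P)\ge e^{-s-C\sqrt{T\log T}}\,W\min_{j<n}L^{(s)}_u(e^sP_j).
\]
Take for $P'$ a piece that attains the minimum.
\end{proof}

\begin{prop}[Dimension-free subadditivity]\label{p:sub}
For $s,u\ge1$ and $T=s+u$,
\begin{equation}\label{e:sub}
 \chi_{s+u}\le\chi_s+\chi_u+C\sqrt{T\log T}.
\end{equation}
Consequently the limit \eqref{e:lambda} exists, and for every $t\ge2$,
\begin{equation}\label{e:finite}
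 \lambda_d(\xi)\le\chi_t/t+C\sqrt{(\log t)/t}.
\end{equation}
\end{prop}

\begin{proof}
We may assume that $T$ is large and that $s\ge u$, so that $20Te^{-s}\le1$.
Lemmas~\ref{l:long} and~\ref{l:cg} show that
\[
 X_{s+u}(2,1)\le X_s(6,1)+\chi_u+C\sqrt{T\log T}
\]
with probability at least $\frac34$. By Lemma~\ref{l:conc}, with probability at
least $\frac34$ the two random variables are within $C\sqrt T$ of $\chi_{s+u}$
and $\chi_s$, respectively. This proves \eqref{e:sub}. The limit exists by the
lemma of de Bruijn and Erd\H os \cite{dBE}, because
$\sum_TT^{-2}\sqrt{T\log T}<\infty$. Iterating \eqref{e:sub} along the scales
$2^jt$ gives \eqref{e:finite}.
\end{proof}

\section{The upper bound via a spherical spin glass}\label{s:up}

In this section $t\ge1$ is fixed and the dimension tends to infinity.

\begin{prop}[Limit at a fixed scale]\label{p:fixed}
For fixed $a$ and $t$,
$\limsup_{d\to\infty}|\chi_t-\Phi_t(a)|\le C\sqrt t$.
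\end{prop}

Let $H$ be the centred Gaussian field on the unit sphere of $\R^N$ with
covariance $\zeta_t(\sigma\cdot\sigma')$. Call $(\sigma_1,\dots,\sigma_n)$ a
\emph{chain} if $\sigma_i\cdot\sigma_{i+1}>1-e^{-2t}$ for all $i<n$ and
$\sigma_1\cdot\sigma_n<0.99$. Define
\[
 Y_N:=-\log\inf_{\text{chains}}\ e^{-t}\sum_ie^{-aH(\sigma_i)/\sqrt N}.
\]
We compute $\lim\E Y_N$ in Section~\ref{ss:chain} and compare $\E Y_{d+1}$ with
$\chi_t$ in Section~\ref{ss:stereo}. Proposition~\ref{p:fixed} is the combination
of these two steps.

\subsection{The cheapest chain}\label{ss:chain}
Let $\Sigma_N(A)$ be the set of $n$-tuples of unit vectors with Gram matrix $A$.
We use the following theorem of Ko \cite{Ko1,Ko2}, in the form stated in
\cite[Theorem 1]{AZ}. If $A$ is positive definite with unit diagonal, then
\begin{equation}\label{e:Ko}
 \lim_{\epsilon\downarrow0}\lim_{N\to\infty}\frac1N\E\log
 \int_{\max_{i,j}|\sigma_i\cdot\sigma_j-A_{ij}|\le\epsilon}
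 e^{\beta\sqrt N\sum_iw_iH(\sigma_i)}\,d\sigma=\mathcal C_{t,\beta}(A,w),
\end{equation}
where $d\sigma$ is the product of the uniform probability measures. This is the
case of that theorem with no external field and coefficients
$\beta_p(i)=\beta w_ip^{-1/2}$ for even $p\le2\lceil e^{2t}\rceil$.

We also use two elementary facts. Since $H$ is a finite sum of Gaussian tensors,
the Lipschitz constant of $H/\sqrt N$ has expectation at most $C_t$. Since the
elements of $\Sigma_N(A)$ are obtained by applying $A^{1/2}$ to orthonormal
frames, this set is continuous in $A$ for the Hausdorff distance, uniformly in
$N\ge n$.

\begin{lem}[Variational formula for chains]\label{l:chain}
The limit defining $\mathcal P_t$ exists, and $\E Y_N\to\Phi_t(a)$ as
$N\to\infty$.
\end{lem}

\begin{proof}
Fix $A$. For $u\in\R^n$ and $N\ge n$ put
\[
 M_N(u):=\E\max_{\sigma\in\Sigma_N(A)}\min_i\big(H(\sigma_i)/\sqrt N-u_i\big).
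\]

\step{Step 1: superadditivity.} We adapt the argument of Guerra and Toninelli
\cite{GT} to a max-min problem. Let $N=N_1+N_2$. For
$\sigma^k\in\Sigma_{N_k}(A)$, $k=1,2$, the vectors
$\sigma_i:=(\sqrt{N_1/N}\sigma^1_i,\sqrt{N_2/N}\sigma^2_i)$ form an element of
$\Sigma_N(A)$. Compare the two arrays
\[
 \sqrt NH(\sigma_i)\qquad\text{and}\qquad
 \sqrt{N_1}H^1(\sigma^1_i)+\sqrt{N_2}H^2(\sigma^2_i),
\]
where $H^1,H^2$ are independent versions of $H$ in dimensions $N_1,N_2$. For two
entries with the same $\sigma$, both covariances equal $N\zeta_t(A_{ij})$. For
any other two entries the covariance of the first array is at most that of the
second, because $\zeta_t$ is convex. Under these conditions Gordon's inequality
\cite{Gor} states that $\E\max_\sigma\min_i$ is at least as large for the first
array as for the second, also after subtracting the same constants from both.
Hence, if $Nu=N_1u^1+N_2u^2$, then
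\[
 NM_N(u)\ge N_1M_{N_1}(u^1)+N_2M_{N_2}(u^2).
\]
By Fekete's lemma $M(u):=\lim_NM_N(u)$ exists, and the same inequality shows
that $M$ is concave. Thus $\mathcal K:=\{u:M(u)\ge0\}$ is closed and convex.

\step{Step 2: attainable profiles.} Let $f\colon\R^n\to\R$ be Lipschitz and
non-decreasing in each coordinate. We claim that, in probability and in mean,
\begin{equation}\label{e:profile}
 \max_{\sigma\in\Sigma_N(A)}f\big((H(\sigma_i)/\sqrt N)_{i\le n}\big)
 \to\sup_{\mathcal K}f .
\end{equation}
Fix $\delta>0$. If $u\in\mathcal K$, then by concentration some profile
$(H(\sigma_i)/\sqrt N)_i$ dominates $u-\delta\mathbf1$ with probability tending
to $1$. Conversely, with probability tending to $1$ all profiles lie in
$[-Ct,Ct]^n$. Each of them then dominates a point $u$ of a fixed finite grid that
is within $\delta$ of it in every coordinate. By concentration, with probability
tending to $1$ this happens only for grid points with $M(u)\ge-\delta$, that is,
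$u-\delta\mathbf1\in\mathcal K$. This proves convergence in probability, and
concentration gives convergence in mean.

\step{Step 3: linear functionals.} By \eqref{e:profile}, the maximum of
$\sum_iw_iH(\sigma_i)/\sqrt N$ over $\Sigma_N(A)$ converges to
$G(w):=\sup_{u\in\mathcal K}w\cdot u$. We identify $G$ by the usual
zero-temperature limit (see also \cite{AZ}). The left-hand side of \eqref{e:Ko}
is at most $\beta G(w)$. The Gram matrix of $n$ uniform points has density
proportional to $\det^{(N-n-1)/2}$. So for large $N$ the domain of integration
has measure at least $e^{-C_AN}$, with $C_A$ independent of $\epsilon$. Given its
Gram matrix, the configuration is uniform on an orbit of the orthogonal group. By
a covering argument it falls within $\delta$ of any given point of that orbit
with probability at least $(\delta/3)^{nN}$. Hence
\[
 \beta\big(G(w)-C_t\delta\big)-C_A-n\log(3/\delta)
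 \le\mathcal C_{t,\beta}(A,w)\le\beta G(w).
\]
Letting $\beta\to\infty$ and then $\delta\downarrow0$ gives
$\mathcal P_t(A,w)=G(w)$.

\step{Step 4: duality.} Apply \eqref{e:profile} to
\[
 f(u):=-\log\sum_ie^{-au_i}=\min_w\Big\{a\,w\cdot u+\sum_iw_i\log w_i\Big\}.
\]
Since $\mathcal K$ is convex, the minimax theorem gives
\[
 \sup_{\mathcal K}f=\min_w\Big\{a\mathcal P_t(A,w)+\sum_iw_i\log w_i\Big\}.
\]

It remains to optimize over $A$ and $n$. We have $\mathcal P_t\le Ct$, and
$\sup|H|/\sqrt N\le Ct$ with probability tending to $1$. Chains with more than
some $n_0(t)$ points are therefore irrelevant, both in $Y_N$ and in
\eqref{e:Phi}. For $n\le n_0$ the set $\mathcal A_{t,n}$ is totally bounded, and
it is dense in the set of Gram matrices of chains. The two facts stated before
the lemma reduce the optimization to a finite net of matrices, with an
arbitrarily small error. Thus $Y_N\to\Phi_t(a)$ in probability, and by
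concentration also in mean.
\end{proof}

\subsection{From the sphere to flat space}\label{ss:stereo}

\begin{lem}[Stereographic comparison]\label{l:stereo}
$\limsup_{d\to\infty}|\E Y_{d+1}-\chi_t|\le C\sqrt t$.
\end{lem}

\begin{proof}
Both terms are $O(t)$, so we may assume that $t\ge5$. For $x\in B(\frac14)$ and
$\delta\ge0$ put
\[
 q_x:=|x|^2+\delta^2,\qquad v_\delta(x):=\frac{(2x,\,1-q_x)}{1+q_x}\in\R^{d+1}.
\]
The map $v_0$ is the inverse stereographic projection. A direct computation gives
\begin{equation}\label{e:id}
 1-v_\delta(x)\cdot v_\delta(y)=\frac{2(|x-y|^2+2\delta^2)}{(1+q_x)(1+q_y)},\qquad
 1+v_\delta(x)\cdot v_\delta(y)=\frac{2(1+2x\cdot y+q_xq_y)}{(1+q_x)(1+q_y)}.
\end{equation}

\step{Step 1: a coupling.} Call a centred Gaussian field on $B(\frac14)$
\emph{negligible} if its variance is at most $C$ and it is $Ce^{Ct}$-Lipschitz as
a map into $L^2$. By \eqref{e:dudley}, the expected supremum of its absolute
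value is at most $C\sqrt{td}$.

Put $\epsilon:=e^{-t}$ and $J:=2\lceil e^{2t}\rceil$. Let
$Z:=\sum_{p\text{ even}}p^{-1/2}H_p$ on the open unit ball of $\R^{d+1}$, where
the $H_p$, $p\ge2$, are independent with covariances $(v\cdot v')^p$. We realize
$H$ as the part of this sum with $p\le J$. We have
$|v_\epsilon-v_0|\le C\epsilon^2$ and $|v_\epsilon|^2\le1-\epsilon^2$. Hence
$Z\circ v_\epsilon-H\circ v_0$ has variance at most
\[
 C\sum_{p\le J}p\,\epsilon^4+\sum_{p>J}p^{-1}(1-\epsilon^2)^p\le C,
\]
and it is negligible.

The covariance of $Z$ is $-\frac12\log(1-(v\cdot v')^2)$. Write
$\hat x:=(\sqrt2x,|x|^2+\epsilon^2)$. By \eqref{e:id} with $\delta=\epsilon$ and
$\delta=1$, the covariance of $Z\circ v_\epsilon$ equals
\begin{equation}\label{e:three}
 \tfrac12\log\frac{|x-y|^2+2}{|x-y|^2+2\epsilon^2}
 -\tfrac12\log\big(1-v_1(x)\cdot v_1(y)\big)-\tfrac12\log(1+\hat x\cdot\hat y),
\end{equation}
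up to a term of the form $\phi(x)+\phi(y)$. Since $|v_1(x)|,|\hat x|\le\frac12$,
expanding the last two logarithms shows that their sum is a difference of two
covariances of negligible fields. The first term of \eqref{e:three} equals
\[
 \int_\R\exp\big(-\tfrac12e^{2r}|x-y|^2\big)\big(1_{[0,t]}(r)+\psi(r)\big)\,dr,
 \qquad\psi(r):=e^{-e^{2(r-t)}}-e^{-e^{2r}}-1_{[0,t]}(r).
\]
Here $\int|\psi|\le C$ and $\int e^{2r}|\psi(r)|\,dr\le Ce^{2t}$. So this term
differs from the covariance of $h_t$ by another such difference.

It follows that there are independent negligible fields $Z_\pm$ such that
$Z\circ v_\epsilon+Z_-$ and $-h_t+Z_+$ have the same increments in law. Their
values at $0$ have variance $O(t)$. We can therefore couple $H$ and $h_t$ so that
\begin{equation}\label{e:couple}
 \E\sup_{B(1/4)}\big|H\circ v_0/\sqrt d-F_t\big|\le C\sqrt t .
\end{equation}
Replacing $\sqrt d$ by $\sqrt{d+1}$ costs $o(1)$ as $d\to\infty$.

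\step{Step 2: paths and chains.} On $B(\frac14)$ the map $v_0$ multiplies
distances by a factor in $[1.88,2]$. Take a path in $B(\frac14)$ whose endpoints
are at distance at least $\frac18$. Record its endpoints and its successive exit
points from balls of radius $e^{-t}/2$. Their images form a chain. By
\eqref{e:couple} and Lemma~\ref{l:osc}(ii), we obtain
$\E Y_{d+1}\ge\E X_t(\frac14,\frac18)-C\sqrt t-o(1)$.

Conversely, stop a chain at its first point at distance more than $0.14$ from
$\sigma_1$. The stopped chain lies within distance $\frac14$ of a point of a
fixed $0.1$-net of the sphere. Hence it lies in one of $C^d$ rotated copies of
the cap $v_0(B(\frac14))$. Its preimage spans a polygon in $B(\frac14)$ with
steps at most $e^{-t}$ and diameter at least $\frac1{16}$. The optimum over
stopped chains in a single cap thus has mean at most
$\E X_t(\frac14,\frac1{16})+C\sqrt t+o(1)$. By concentration, taking the maximum
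over the caps adds at most $C\sqrt t$. Lemma~\ref{l:conc} completes the proof.
\end{proof}

\subsection{Proof of the upper bounds in Theorem~\ref{t:main}}
By Proposition~\ref{p:fixed}, the sequence $\Phi_t(a)$ inherits \eqref{e:sub}.
Hence $\Lambda(a)$ exists. By Lemma~\ref{l:osc}(i), the functions $\lambda_d$,
$1-\xi Q_d$ and $\Lambda$ are $C$-Lipschitz in $a$. It therefore suffices to
prove \eqref{e:main} for $\xi_d=a/\sqrt d$. The same is true of the last
assertion of the theorem, because $Q_d$ is non-increasing and, by
\eqref{e:easy} below, non-negative.

Letting first $d\to\infty$ and then $t\to\infty$ in \eqref{e:finite}, we get
$\limsup_d\lambda_d(\xi_d)\le\Lambda(a)$. Next, $D_t\ge S_t$ and
$D_t\ge e^{-t}\inf_{B(e^{-t})}e^{\xi h_t}$. For fixed $d$ the last expression is
$e^{-t+O(\sqrt t)}$ in probability. Together with Lemma~\ref{l:conc} this gives
\begin{equation}\label{e:easy}
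 1-\xi Q_d(\xi)\le\min\{\lambda_d(\xi),1\},
\end{equation}
and both upper bounds follow. \qed

\section{The lower bound via gluing}\label{s:low}

We need to concatenate near-optimal paths. Such paths need not meet, and when
$\Lambda>1$ it is too expensive to join them at typical points. We therefore join
them at points where the field is favourable on every scale. In
Section~\ref{ss:bridge} we construct paths that end at such points. In
Section~\ref{ss:gaps} we use these paths to connect any two such points, and in
Section~\ref{ss:iter} we iterate the result at fixed $d$.

Fix $a$ and write $\Lambda=\Lambda(a)$. Let $k\in\mathbb N$, $t=km$ and
\[
 \vep:=\sqrt{t\log t}+\max_{1\le u\le2t}|\Phi_u(a)-\Lambda u| .
\]
For fixed $k$ we have $\vep=o(t)$ as $m\to\infty$. We take $m$ large, and in
particular so that
\begin{equation}\label{e:par}
 k\vep\le m,\qquad t^4\le e^{m/2}.
\end{equation}
We then take $d$ large, depending on $k$ and $m$. By Proposition~\ref{p:fixed} we
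may assume that $|\chi_u-\Lambda u|\le C\vep$ for all $u\le2t$. Constants $C$ do
not depend on $k$, $m$ or $d$. The phrase \emph{with high probability} refers to
the limit $d\to\infty$.

\subsection{Bridges between deep points}\label{ss:bridge}

\begin{defi}[Deep points and bridges]
A point $x$ is \emph{$(u,\Delta)$-deep} if
\[
 aF_s(x)\ge(\Lambda-1)s-\Delta\qquad\text{for all }0\le s\le u .
\]
A path $P\subset B(z,C_0e^m)$ is a \emph{$u$-bridge} for $(z,z')$, with constant
$C_0$, if
\[
 L_u(P)\le\exp\big(-\Lambda u+C_0\sqrt{mt}\big)
\]
and its endpoints are $(u,C_0\vep)$-deep and lie in $B(z,C_0t)$ and $B(z',C_0t)$,
respectively.
\end{defi}

The two error terms have different roles. The error $\sqrt{mt}$ in the length is
paid only once. The error in the depth of the endpoints will be paid about $k$
times, so it has to be much smaller.

\begin{lem}[Existence of bridges]\label{l:bridge}
There is a constant $C_0$ such that, for large $d$, all $1\le u\le t$ and all
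$z,z'$ with $e^m\le|z-z'|\le e^{m+1}$, a $u$-bridge for $(z,z')$ with constant
$C_0$ exists with probability at least $1-e^{-6td}$.
\end{lem}

\begin{proof}
\step{Step 1: a bridge somewhere.} With high probability the conclusions of
Lemmas~\ref{l:long} and~\ref{l:cg} hold with $T=2t$, and
\[
 X_{m+u}(6,3)\ge\Lambda(m+u)-C\vep,\qquad X_m(6,1)\le\Lambda m+C\vep,\qquad
 \sup_{B(6)}|F_m|\le Cm .
\]
Choose a path $P\subset B(6)$ from some point $y$ to $\partial B(y,3)$ with
$L_{m+u}(P)\le e^{-\Lambda(m+u)+C\vep}$. Then
$L^{(m)}_u(e^mP)\le e^{-\Lambda u+Cm}$. The path has one subpath crossing
$\{|x-y|\le1\}$ and another crossing $\{2\le|x-y|\le3\}$. Apply
Lemma~\ref{l:cg} with $s=m$ to each of them. We obtain subpaths $P_1,P_2$ of
$e^mP$, with diameters in $[40t,80t]$ and mutual distance in $[e^m,4e^m]$, such
that
\[
 L^{(m)}_u(P_i)\le e^{-\Lambda u+C\vep},\qquad i=1,2 .
\]
Let $x\in P_i$ and $s\le u$. Then $P_i$ contains a subpath from $x$ to
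$\partial B(x,20te^{-s})$ that stays inside this ball. Apply Lemma~\ref{l:long}
to that subpath, dilated by $e^s$, and to the field $F^{(m+s)}_{u-s}$. Together
with Lemma~\ref{l:osc}(ii) this gives
\[
 L^{(m)}_u(P_i)\ge\exp\big(-s-aF^{(m)}_s(x)-\Lambda(u-s)-C\vep\big).
\]
Comparing the last two displays, we see that every point of $P_1\cup P_2$ is
$(u,C\vep)$-deep for $F^{(m)}$.

\step{Step 2: prescribed ends.} Let $\mathcal E(z,z')$ be the following event.
There is a path in $B(z,Ce^m)$ with $L_u\le e^{-\Lambda u+Cm}$ that has two
subpaths of diameter at least $8t$, contained in $B(z,Ct)$ and $B(z',Ct)$, all of
whose points are $(u,C\vep)$-deep.

Recall that $F^{(m)}$ has the law of $F$. A $1$-net of $B(6e^m)$ has at most
$e^{Cmd}$ points. By Step~1 there is a deterministic pair $z_0,z_0'$ with
$\frac12e^m\le|z_0-z_0'|\le5e^m$ for which this event has probability at least
$e^{-Cmd}$, even with $40t$ in place of $8t$. This pair is mapped to $(z,z')$ by
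an isometry followed by a dilation with ratio in $[\frac15,2e]$. By
Lemma~\ref{l:osc}(iii), with $K$ a sufficiently large constant, we get
$\P(\mathcal E(z,z'))\ge e^{-Cmd}$ after enlarging $C$.

Now apply Lemma~\ref{l:loc} with $b=Cm$. With high probability there is
$\tilde F\in\mathcal E(z,z')$ that differs from $F$ by at most $C\sqrt{mt}$
everywhere, and by at most $C\sqrt m\le C\vep$ outside a union of fewer than $t$
unit balls. Such a union cannot cover a connected set of diameter $8t$. So each
of the two subpaths has a point outside it. The part of the path between these
two points is a bridge for $F$. Hence a bridge for $(z,z')$ exists with high
probability.

\step{Step 3: improving the probability.} Take a unit vector $e\perp z'-z$, and
consider the $t$ hyperplanes $z+2je+e^\perp$, $1\le j\le t$. The restriction of
$F$ to each of them is $\sqrt{1-1/d}$ times the corresponding field in dimension
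$d-1$. By Lemma~\ref{l:osc}(i), with high probability this factor changes the
field by $o(1)$ in the relevant ball. By Step~2 in dimension $d-1$, with
probability at least $\frac12$ every one of the hyperplanes contains a bridge
for $(z,z')$.

Apply Lemma~\ref{l:loc} to this event with $b=6t$. An open unit ball meets at
most one of the hyperplanes, so one of them avoids the exceptional set. On that
hyperplane $|F_s-\tilde F_s|\le4\sqrt{6t}\le C\vep$ for all $s\le t$. Its bridge
for $\tilde F$ is therefore a bridge for $F$, with a larger constant.
\end{proof}

\subsection{Connecting deep points}\label{ss:gaps}

\begin{prop}[Two-point estimate]\label{p:two}
With high probability, $B(t^2)$ contains a $(t,C_0\vep)$-deep point, and any two
$(t,C_0\vep)$-deep points of $B(t^2+1)$ are joined by a path $P\subset B(t^3/2)$
with
\[
 L_t(P)\le\exp\big(-\Lambda t+Ct/\sqrt k\big).
\]
\end{prop}

\begin{proof}
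The first claim follows from Lemma~\ref{l:bridge} with $u=t$ and $z=0$. For the
second, consider the pairs $z,z'\in B(e^{2t})$ with $e^m\le|z-z'|\le e^{m+1}$.
They have a $1$-net of size at most $e^{5td}$. By Lemma~\ref{l:bridge}, with high
probability every such pair has a $(t-s)$-bridge for $F^{(s)}$, with constant
$C$, for every $0\le s<t$. We also assume the bounds of Lemma~\ref{l:osc}(ii)
with $R=Ct$ and with $R=Ce^m$.

Call a pair $x\ne y$ of $(t,\Delta)$-deep points in $B(t^3)$ with
$r:=|x-y|\le e^m$ a \emph{gap}. Let $s\ge0$ be the integer with
$e^m\le e^sr<e^{m+1}$.

\step{Case $s\ge t$:} We close the gap by a straight segment. Its length is at
most
\[
 e^{m+1-t}e^{-aF_t(x)+C\sqrt{mt}}\le\exp\big(-\Lambda t+\Delta+C\sqrt{mt}\big).
\]

\step{Case $s<t$:} Take a $(t-s)$-bridge for $(e^sx,e^sy)$ and the field
$F^{(s)}$, and shrink it by the factor $e^{-s}$. The resulting path lies in
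$B(x,Cr)$, where $F_s\ge F_s(x)-C\sqrt{mt}$. Its length is at most
\[
 e^{-s-aF_s(x)}e^{-\Lambda(t-s)+C\sqrt{mt}}
 \le\exp\big(-\Lambda t+\Delta+C\sqrt{mt}\big).
\]
Its first endpoint $x'$ satisfies $|x'-x|\le Cte^{-s}\le e^{-m/2}r$. For $j\le s$
we have $F_j(x')\ge F_j(x)-C\vep$. For $s<j\le t$ we have
$F_j(x')=F_s(x')+F^{(s)}_{j-s}(e^sx')$, and $e^sx'$ is $(t-s,C\vep)$-deep for
$F^{(s)}$. Hence $x'$ is $(t,\Delta+C\vep)$-deep. The same holds for the other
endpoint. We are left with at most two gaps, each smaller by a factor
$e^{-m/2}$, and with $\Delta$ increased by $C\vep$.

\medskip
Start from the two given points and repeat this procedure. After at most $2k$
rounds only the first case occurs. The final path has at most $2^{2k+1}$ pieces
and stays in $B(Ct^2)\subset B(t^3/2)$. Throughout,
$\Delta\le Ck\vep\le Cm$ by \eqref{e:par}. Since $k\le m\le\sqrt{mt}=t/\sqrt k$,
the claim follows.
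\end{proof}

\subsection{Proof of the lower bounds in Theorem~\ref{t:main}}\label{ss:iter}
We now iterate Proposition~\ref{p:two} over the scales $t,2t,3t,\dots$. To keep
the errors from growing with the scale, we build the oscillation of the field
into the length. Put
\[
 \omega_s(x):=\sup_{B(x,t^3e^{-s})}e^{-aF_s},\qquad
 L^*_s(P):=\int_P\omega_s(x)\,|dx|\ \ge L_s(P).
\]
By Lemma~\ref{l:osc}(ii), Proposition~\ref{p:two} also holds with $L^*_t$ in
place of $L_t$. Let $\mathcal G(z)$ be the event in this version of the
proposition, translated by $z$.

For each $z$ choose a $(t,C_0\vep)$-deep point $\pi(z)\in B(z,t^2)$ if there is
one, and put $\pi(z):=z$ otherwise. If $|z-z'|\le1$, then $\pi(z)$ and $\pi(z')$
are joined in $B(z,t^3/2)$ by a path, which we call a \emph{link}, whose
$L^*_t$-length is at most
\[
 U(z,z'):=e^{-\Lambda t+Ct/\sqrt k}+V(z)1_{\mathcal G(z)^c\cup\mathcal G(z')^c},
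 \qquad V(z):=3t^2\sup_{B(z,t^3)}e^{-aF_t}.
\]
Indeed, off the event $\mathcal G(z)\cap\mathcal G(z')$ we use a straight
segment. By \eqref{e:dudley}, $\E V(z)^2\le e^{Ct}$ uniformly in $d$. Hence, for
all large $d$,
\begin{equation}\label{e:theta}
 4\,\E U(z,z')\le\vartheta:=e^{-(\Lambda-C/\sqrt k)t}.
\end{equation}
Fix such a $d$ for the rest of the proof.

\step{Refining a path.} Let $s=nt$ with $n\ge1$, condition on $F_s$, and let $P$
be a path of diameter at least $1$. Divide $P$ into arcs of Euclidean length
between $e^{-s}/4$ and $e^{-s}/2$. Let $z_j$ minimize $\omega_s$ on the $j$-th
arc. Then
\[
 |z_j-z_{j+1}|\le e^{-s},\qquad\sum_je^{-s}\omega_s(z_j)\le4L^*_s(P).
\]
Concatenate the links for the field $F^{(s)}$ and the pairs
$(e^sz_j,e^sz_{j+1})$, and shrink the result by $e^{-s}$. Call this path $P'$. It
stays within $t^3e^{-s}$ of $P$, and its endpoints are within $(t^2+1)e^{-s}$ of
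those of $P$. If $x$ lies on the $j$-th link, then
$B(x,t^3e^{-s-t})\subset B(z_j,t^3e^{-s})$. Therefore
\[
 L^*_{s+t}(P')\le\sum_je^{-s}\omega_s(z_j)\,U^{(s)}(e^sz_j,e^sz_{j+1}),
\]
where $U^{(s)}$ is defined from $F^{(s)}$. Since $F^{(s)}$ is independent of
$F_s$, the conditional mean of the right-hand side is at most
$\vartheta L^*_s(P)$.

\step{Set-to-set distances.} Put $\rho_n:=\sum_{1\le j<n}t^3e^{-jt}<\frac12$. Let
$\mathcal S_n$ be the infimum of $L^*_{nt}$ over paths that stay within $\rho_n$
of the segment $[-e_1,e_1]$ and whose two ends are within $\rho_n$ of $-e_1$ and
$e_1$. The refinement gives $\E\mathcal S_{n+1}\le\vartheta\,\E\mathcal S_n$, and
$\E\mathcal S_1<\infty$. Since $S_{nt}\le\mathcal S_n$, Jensen's inequality yields
\begin{equation}\label{e:lowset}
 \lambda_d(\xi)\ge\Lambda-C/\sqrt k .
\end{equation}

\step{Point-to-point distances.} Let $\mathcal D_n$ be the infimum of $L^*_{nt}$
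over paths from $0$ to $e_1$ that stay within $\rho_n$ of the segment $[0,e_1]$.
After each refinement we restore the endpoints by two straight segments. With
$s=nt$, this gives
\[
 \E[\mathcal D_{n+1}\mid F_s]\le\vartheta\mathcal D_n
 +e^{-s}\big(\omega_s(0)+\omega_s(e_1)\big)\E V(0).
\]
Let $0<p<1$. By \eqref{e:dudley}, the oscillation of $F_s$ on $B(t^3e^{-s})$ has
exponential moments that are bounded uniformly in $s$. The Cauchy--Schwarz
inequality then gives $\E\,\omega_s(0)^p\le C_te^{p^2\xi^2s}$, and so
\[
 \E\mathcal D_{n+1}^p\le\vartheta^p\,\E\mathcal D_n^p+C_te^{-p(1-p\xi^2)nt}.
\]
We have $D_{nt}\le\mathcal D_n$. Using Markov's inequality and \eqref{e:Q}, and
then letting $p\downarrow0$, we obtain
\begin{equation}\label{e:lowpt}
 1-\xi Q_d(\xi)\ge\min\{\Lambda-C/\sqrt k,\,1\}.
\end{equation}

For each $k$, the bounds \eqref{e:lowset} and \eqref{e:lowpt} hold for all large
$d$. This proves \eqref{e:main}. If $\Lambda>1$, choose $k$ with
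$\Lambda-C/\sqrt k>1$. Then \eqref{e:easy} and \eqref{e:lowpt} give
$Q_d(\xi)=0$. \qed

\section{Bounds on the limit and the phase diagram}\label{s:bounds}

\subsection{Proof of Theorem~\ref{t:bounds}}
The first two arguments are those of \cite{DG,CZ1}. For fixed $d$, a union bound
over an $e^{-t}$-net and Lemma~\ref{l:osc}(ii) give
$\E\sup_{B(2)}|F_t|\le(\sqrt2+o(1))t$. So $\lambda_d$ is $\sqrt2$-Lipschitz in
$a$, and it vanishes at $a=0$. By Theorem~\ref{t:main}, $\Lambda$ is
$\sqrt2$-Lipschitz and $\Lambda(a)\le\sqrt2a$.

For $a'>a$, write $a'F$ in law as $aF+bF'$, where $F'$ is an independent copy and
$b^2=a'^2-a^2$. Averaging over $F'$ multiplies the length of a path by
$e^{b^2t/(2d)}$. Hence passing from $a$ to $a'$ lowers $\lambda_d$ by at most
$b^2/(2d)$, and $\Lambda$ is non-decreasing.

For the lower bound we deform a segment scale by scale. Multiscale deformations
of paths were used in the plane by Ding and Goswami \cite{DGo}. Here we push the
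path along the gradient of the field. Fix $t$, $\eta>0$ and a small $\delta>0$
such that $J:=t/\delta$ is an integer. For $0\le j<J$ put
\[
 g_j:=F_{(j+1)\delta}-F_{j\delta},\quad c_j:=\eta e^{-2j\delta},\quad
 \mu_j:=\int_{j\delta}^{(j+1)\delta}e^{2r}dr,\quad
 \nu_j:=\int_{j\delta}^{(j+1)\delta}e^{4r}dr .
\]
Define paths indexed by $\tau\in[-1,1]$ by
\[
 y_0(\tau):=\tau e_1,\qquad y_{j+1}:=y_j+c_j\nabla g_j(y_j).
\]
Fix $\tau$. All limits below are in probability as $d\to\infty$.

By \eqref{e:cov}, the vectors $\nabla g_j(x)$ and $\nabla^2g_j(x)v$ are centred
Gaussian, with covariances $\mu_jI/d$ and $\nu_j(|v|^2I+2vv^{\top})/d$. By
stationarity, $y_{j+1}-y_j$ is independent of $g_0,\dots,g_{j-1}$. It follows
that
\begin{equation}\label{e:flow}
\begin{split}
 |y_J-y_j|^2&\to\sum_{i\ge j}c_i^2\mu_i\le\tfrac12\eta^2e^{4\delta}e^{-2j\delta},\\
 |y_J'|^2&\to\prod_{i<J}(1+c_i^2\nu_i)\le\exp(\eta^2e^{4\delta}t),
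\end{split}
\end{equation}
and that $\E|y_J'|^2$ is bounded uniformly in $d$ and $\tau$.

Condition on $y_j$, on $\nabla g_j(y_j)$ and on the later increments, and put
$z:=y_J-y_j$. Then $g_j(y_J)$ is Gaussian with variance at most $\delta/d$ and
mean
\[
 \frac{z\cdot\nabla g_j(y_j)}{\mu_j}\int_{j\delta}^{(j+1)\delta}
 e^{2r}\exp\big(-\tfrac12e^{2r}|z|^2\big)\,dr .
\]
We have $z\cdot\nabla g_j(y_j)\to c_j\mu_j\ge\eta\delta$. Using \eqref{e:flow}
and summing over $j$, we obtain
\[
 F_t(y_J(\tau))\ge\eta t\exp\big(-\tfrac14\eta^2e^{6\delta}\big)-o(1).
\]

The bound on $\E|y_J'|^2$ gives equicontinuity in $\tau$. So by \eqref{e:flow},
with probability tending to $1$ the whole path $y_J$ lies in $B(3+\eta)$, where
$|F_t|\le C_\eta t$. Its endpoints are at distance at least $2-o(1)$, since the
displacements in the direction $e_1$ tend to $0$. The same second moment bound
allows us to integrate the pointwise estimates over $\tau$. Thus, with
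probability tending to $1$,
\[
 X_t(3+\eta,1)\ge t\Big(a\eta\exp\big(-\tfrac14\eta^2e^{6\delta}\big)
 -\tfrac12\eta^2e^{4\delta}\Big)-1 .
\]
Apply Lemma~\ref{l:conc} and Proposition~\ref{p:fixed}, let $\delta\downarrow0$,
and then let $t\to\infty$. This gives the lower bound in \eqref{e:bounds}, which
is positive for small $\eta$. \qed

\subsection{Proof of Corollary~\ref{c:phase}}
Taking $\eta=1$ in \eqref{e:bounds} gives $\Lambda(2)\ge2e^{-1/4}-\frac12>1$.
Part (c) follows from Theorem~\ref{t:main}, since $Q_d$ is non-increasing and
non-negative.

Put $q(a):=\max\{1-\Lambda(a),0\}/a$. By Theorem~\ref{t:bounds}, $q$ is
continuous, tends to $\infty$ as $a\downarrow0$, vanishes at $a=2$, and is
strictly decreasing where it is positive. By Theorem~\ref{t:main},
$Q_d(a/\sqrt d)/\sqrt d\to q(a)$. Since $Q_d$ is monotone, for each $c>0$ any
solutions $\xi_d$ of $Q_d(\xi_d)=c\sqrt d$ satisfy $\sqrt d\,\xi_d\to q^{-1}(c)$.

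The choice $c=\sqrt2$ gives the limit in (a). The upper bound in
\eqref{e:bounds} gives $a_c\ge1/(2\sqrt2)$. The lower bound with $\eta=\frac12$
gives $\Lambda(0.6)+0.6\sqrt2>1$, so $a_c<0.6$. The choice $c=1/g+g/2$ gives
$\mathsf d_\gamma/d\to g/a(g)$. This is the limit in (b), and the strict
inequality holds because $\Lambda>0$. \qed

\begin{thebibliography}{99}\small

\bibitem{AZ} A.~Auffinger and Y.~Zhou. On properties of the spherical mixed
vector $p$-spin model. \emph{Stochastic Process. Appl.} 146, 2022.
arXiv:2007.06019.

\bibitem{BK} G.~Ben Arous and P.~Kivimae. Wandering exponents and the free energy
of the high-dimensional elastic polymer. arXiv:2605.05631.

\bibitem{Bor} C.~Borell. The Brunn--Minkowski inequality in Gauss space.
\emph{Invent. Math.} 30, 1975.

\bibitem{dBE} N.~G. de Bruijn and P.~Erd\H os. Some linear and some quadratic
recursion formulas II. \emph{Indag. Math.} 14, 1952.

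\bibitem{CZ1} A.~A. Contreras Hip and Z.~Zhuang. Bounds on the distance exponent
for higher-dimensional Liouville first passage percolation. arXiv:2504.09141.

\bibitem{CZ2} A.~A. Contreras Hip and Z.~Zhuang. Weak exponential metrics for
high-dimensional log-correlated Gaussian fields. arXiv:2512.06292.

\bibitem{DDDF} J.~Ding, J.~Dub\'edat, A.~Dunlap and H.~Falconet. Tightness of
Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math.
IH\'ES} 132, 2020.

\bibitem{DGo} J.~Ding and S.~Goswami. Upper bounds on Liouville first-passage
percolation and Watabiki's prediction. \emph{Comm. Pure Appl. Math.} 72, 2019.

\bibitem{DG} J.~Ding and E.~Gwynne. The fractal dimension of Liouville quantum
gravity: universality, monotonicity, and bounds. \emph{Comm. Math. Phys.} 374,
2020.

\bibitem{DGZ1} J.~Ding, E.~Gwynne and Z.~Zhuang. Tightness of exponential metrics
for log-correlated Gaussian fields in arbitrary dimension. arXiv:2310.03996.

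\bibitem{DGZ2} J.~Ding, E.~Gwynne and Z.~Zhuang. Percolation of thick points of
the log-correlated Gaussian field in high dimensions. arXiv:2410.22075.

\bibitem{FB} Y.~V. Fyodorov and J.-P. Bouchaud. Statistical mechanics of a single
particle in a multiscale random potential: Parisi landscapes in
finite-dimensional Euclidean spaces. \emph{J. Phys. A} 41, 2008.

\bibitem{Gor} Y.~Gordon. Some inequalities for Gaussian processes and
applications. \emph{Israel J. Math.} 50, 1985.

\bibitem{GT} F.~Guerra and F.~L. Toninelli. The thermodynamic limit in mean field
spin glass models. \emph{Comm. Math. Phys.} 230, 2002.

\bibitem{GM} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville
quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.

\bibitem{Ko1} J.~Ko. Free energy of multiple systems of spherical spin glasses
with constrained overlaps. \emph{Electron. J. Probab.} 25, 2020.

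\bibitem{Ko2} J.~Ko. The Crisanti--Sommers formula for spherical spin glasses
with vector spins. arXiv:1911.04355.

\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}.
Springer, 1991.

\bibitem{MP} M.~M\'ezard and G.~Parisi. Replica field theory for random
manifolds. \emph{J. Phys. I} 1, 1991.

\end{thebibliography}
\end{document}
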